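\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Mon}{Mon}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\oo{\mathcal O}
\newcommand\tv{\mathsf t}
\newcommand\tdel{\tilde\delta}
\newcommand\sgn{\mathrm{sgn}}
\newcommand\HK{hyper-K\"ahler}

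\begin{document}
\title[Derived equivalences of twisted hyper-K\"ahler varieties]{Derived equivalences of twisted hyper-K\"ahler varieties of Kummer and $K3^{[n]}$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which isometries of extended Mukai lattices are induced by derived equivalences of twisted projective \HK{} manifolds of Kummer type or of $K3^{[n]}$-type. This gives a derived Torelli theorem for both series, with no restriction on the dimension, the Picard rank or the $B$-field. Then we show that if two projective fourfolds of $K3^{[2]}$-type have Hodge isometric transcendental lattices, each is a fine moduli space of slope stable bundles on the other, and the universal bundle induces a derived equivalence.
\end{abstract}
\subjclass{14J42, 14F08}
\keywords{\HK{} manifolds, generalised Kummer varieties, twisted derived categories, Fourier--Mukai partners}
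\maketitle

\section{Introduction}
Derived equivalences of projective K3 surfaces are well understood. Two such surfaces are derived equivalent precisely when their Mukai lattices, or equivalently their transcendental lattices, are Hodge isometric \cite{Mu2,Or1}. The isometries which occur are those preserving the orientation \cite{HMS}, and each of the two surfaces is a fine moduli space of slope stable bundles on the other \cite{H2}.

In higher dimension, Taelman \cite{T} attached to an equivalence an isometry of rational extended Mukai lattices. Beckmann \cite{Be} showed that in $K3^{[n]}$-type it preserves an integral lattice, and hence the transcendental lattice. G.~and M.~Kapustka \cite{KK} asked whether, conversely, the transcendental lattice determines the derived category. They proved this for fourfolds of $K3^{[2]}$-type of Picard rank one and degree $2d$, provided that $d\equiv1\bmod4$, or $8\mid d$, or the polarisation has divisibility $2$. In the other degrees they obtained a twisted equivalence, and they expected the untwisted statement to fail.

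For $K3^{[n]}$-type with $n>2$ the transcendental lattice is too weak an invariant \cite{MM}. On the positive side, birational varieties of this type are derived equivalent, also with twists \cite{MSYZ}, and Zhang \cite{Z} produced twisted equivalences from Hodge isometries satisfying numerical conditions. For Kummer type, Magni \cite{Mag} and Yang \cite{Ya} lifted certain equivalences of abelian surfaces, and Donovan, Wang and Zhang \cite{DWZ} proved that birational varieties are derived equivalent. All these results bear on the following question.

\begin{prob}\label{prob}
Which isometries are induced by derived equivalences of twisted \HK{} varieties?
\end{prob}

We answer it for both infinite series. Let $X$ be a \HK{} manifold of dimension $2n\ge4$. Put $(m,N)=(n-1,1)$ if $X$ is of $K3^{[n]}$-type, and $(m,N)=(n+1,n+1)$ if $X$ is of Kummer type. Then $H^2(X,\ZZ)=L\oplus\ZZ\delta$, with $L$ even unimodular and $\delta^2=-2m$. Let
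$$V_X=\QQ\alpha_0\oplus H^2(X,\QQ)\oplus\QQ\beta,$$
where $\alpha_0,\beta$ are isotropic, orthogonal to $H^2$, and $(\alpha_0,\beta)=-1$. A class $\lambda\in H^2$ acts by
$$e^\lambda(r\alpha_0+l+s\beta)=r\alpha_0+(l+r\lambda)+\bigl(s+(l,\lambda)+r\lambda^2/2\bigr)\beta.$$
We consider the lattices
$$\Lambda_X=e^{-\delta/2}\bigl(\ZZ\alpha_0\oplus H^2(X,\ZZ)\oplus\ZZ\beta\bigr),\qquad \Lambda'_X=\{x\in\Lambda_X : N\mid(x,\beta)\}.$$
They do not depend on $\delta$, since $\delta/2$ represents the only element of order two in the discriminant group. In $K3^{[n]}$-type both are Beckmann's lattice.

A \emph{twisted variety} is a pair $(X,B)$ with $X$ projective and $B\in H^2(X,\QQ)$. It has a derived category $D^b(X,B)$ of twisted sheaves. It also defines a Hodge structure on $\Lambda_X$, whose $(2,0)$-part is spanned by $e^B\sigma_X$, where $\sigma_X$ is the symplectic form. We call an isometry $g\colon\Lambda_X\to\Lambda_Y$ \emph{admissible} if, after the two sides are identified by a parallel transport operator,
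\begin{itemize}
\item $g$ preserves the orientation of positive four-spaces;
\item $g$ acts on the discriminant group by a sign $\chi(g)$;
\item in Kummer type, $\det g=\chi(g)$ and $g(\Lambda'_X)=\Lambda'_Y$.
\end{itemize}
An equivalence induces an isometry $V_X\to V_Y$, defined up to sign (Proposition \ref{LLV}). Our main results are the following.

\begin{thm}\label{main1}
Let $(X,B)$ and $(Y,B')$ be twisted varieties of dimension $2n\geq4$, both of Kummer type or both of $K3^{[n]}$-type. An isometry $V_X\to V_Y$ is induced by an equivalence $D^b(X,B)\to D^b(Y,B')$ if and only if it restricts to an admissible Hodge isometry $\Lambda_X\to\Lambda_Y$. In particular, the two categories are equivalent if and only if such an isometry exists.
\end{thm}

In the setting of \cite{KK} we can remove the hypotheses on the Picard rank, the degree and the divisibility, and also describe the partner as a moduli space.

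\begin{thm}\label{main2}
For projective fourfolds $X$, $Y$ of $K3^{[2]}$-type the following are equivalent.
\begin{enumerate}
\item The transcendental lattices $T_X$ and $T_Y$ are Hodge isometric.
\item $D^b(X)\simeq D^b(Y)$.
\item Some vector bundle on $X\times Y$ is the kernel of an equivalence and identifies $Y$ with a connected component of the moduli space of slope stable bundles on $X$, for some polarisation.
\end{enumerate}
\end{thm}

So the restrictions on $d$ in \cite{KK} are not sharp. The partners in Picard rank one are counted in Corollary \ref{count}.

Theorem \ref{main1} is proved in Sections \ref{exist} and \ref{necess}. We start from bundles which deform along twistor paths, following Markman \cite{Mar1} and \cite{KK}. In Kummer type, such bundles between manifolds do not give enough isometries (Remark \ref{why}). We therefore construct in Section \ref{bundles} equivalences with quotient stacks by groups of translations, twisted by a cocycle of the group. Composing two of them settles the case of maximal Picard rank; a change of birational model is handled through a common third variety, as in \cite{MSYZ}. Other Picard ranks are reached by deforming the kernel and applying Verbitsky's description of orbit closures in the period domain \cite{V3}.

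For the converse, we first treat equivalences fixing the class of a point. In the spirit of \cite{HMS}, we deform them until the only coherent twisted sheaves are supported at points. A computation with transvections then gives the general case. Theorem \ref{main2} is proved in Section \ref{fourfolds}, and Section \ref{summary} lists what remains open.

\section{Preliminary}
In this section we fix the notation and study how equivalences act on cohomology and how they deform. Equivalences are exact and $\CC$-linear, hence of Fourier--Mukai type \cite{CS}.

\subsection{Lattices}\label{lattices}
We fix a deformation type and the lattice $H=L\oplus\ZZ\delta$. All marked manifolds are taken in one connected component of the moduli space, containing a Hilbert scheme or a generalised Kummer variety with a marking induced from the surface. Thus $V_X\supset\Lambda_X\supset\Lambda_X'$ become fixed objects $V\supset\Lambda\supset\Lambda'$. We use the Torelli theorem in the following form \cite{Mar2,AV}. Every period is attained. The marked manifolds with a given period correspond, through their K\"ahler cones, to the chambers cut out in the positive cone by a locally finite set of hyperplanes orthogonal to classes in $\Pic$.

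We write $(r,l,s)=e^{-\delta/2}(r\alpha_0+l+s\beta)$, $\alpha=(1,0,0)$ and $\tdel=(0,\delta,0)$. For $u$ isotropic and $x\perp u$, the Eichler transvection
$$\tv(u,x)(z)=z+(x,z)u-(u,z)x-\tfrac12x^2(u,z)u$$
is additive in $x$ and depends only on $u\wedge x$. We have $e^\lambda=\tv(\beta,\lambda)$.

Let $G\subset O(\Lambda)$ be the group of admissible isometries, and let $G^\sharp\supset G$ be defined by omitting the condition on $\Lambda'$. Both groups contain $-1$. The transvection $\tv(u,x)$ lies in $G^\sharp$ if $u,x\in\Lambda$, and in $G$ if $u,x\in\Lambda'$. By Eichler's criterion \cite{GHS}, in an even lattice containing two orthogonal hyperbolic planes, vectors of divisibility one with the same square are related by integral transvections. In particular $G^\sharp$ is transitive on isotropic vectors of divisibility one.

The monodromy group $\Mon\subset O(H)$ consists of the isometries which preserve the orientation of positive three-spaces and act on the discriminant group by a sign, this sign being the determinant in Kummer type \cite{Mar2,Mar3,Mo}. So the stabiliser of $\beta$ in $G^\sharp$ is
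$$P=\{e^\lambda h:\lambda\in H,\ h\in\Mon\}\subset G.$$

Let $g\in G^\sharp$ with $(g\beta,\beta)\ne0$, and change its sign so that $r=-(g\beta,\beta)>0$. Define $\mu,\mu'\in H_\QQ$ by
\begin{equation}\label{slopes}
g^{-1}\beta=re^{-\mu}\alpha_0,\qquad g\beta=re^{\mu'}\alpha_0.
\end{equation}
Then $e^{-\mu'}ge^{-\mu}$ exchanges $\beta$ and $r\alpha_0$. We denote its restriction to $H_\QQ$ by $-\psi_g$. The isometry $\psi_g$ preserves the orientation of positive three-spaces.

\subsection{Brauer classes}
Let $b$ be a closed complex two-form. We describe a $b$-twisted vector bundle as a smooth bundle $E$ with an operator $\bar\partial$ of square $-2\pi i\,b^{0,2}$. The category of twisted sheaves depends only on the class of $b^{0,2}$; on a \HK{} manifold we may take for $b^{0,2}$ a multiple of $\bar\sigma$. The Mukai vector $v(E)=\ch(E)\sqrt{\td}$ is that of the smooth bundle. For rational $B$ this is the convention of \cite{HS}, and the cohomological transforms $\Phi^H$ are compatible with composition. Tensoring with a smooth line bundle of class $\lambda$ is an equivalence $D^b(X,B)\to D^b(X,B+\lambda)$ acting as $e^\lambda$.

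Let $Q\subset\mathbb P(V_\CC)$ be given by $y^2=0$, $(y,\bar y)>0$. Its points are also oriented positive planes in $V_\RR$. The \emph{period} of a marked pair $(X,B)$ is $[e^B\sigma_X]\in Q\cap\beta^\perp$. Let $T(y)\subset V$ be the smallest rational subspace whose complexification contains $y$, and put $\Lambda_y=\Lambda\cap T(y)^\perp$. We call $y$ \emph{algebraic} if $T(y)$ is nondegenerate with exactly two positive directions. By Huybrechts' projectivity criterion, the algebraic points of $Q\cap\beta^\perp$ are exactly the periods of marked twisted varieties.

If $g$ as in \eqref{slopes} is a Hodge isometry from $(X,B)$ to $(Y,B')$, then $\mu+B$ and $\mu'-B'$ are of type $(1,1)$, and $\psi_g$ is a Hodge isometry $H^2(X,\QQ)\to H^2(Y,\QQ)$.

\subsection{The action on cohomology}
The Looijenga--Lunts--Verbitsky (LLV) algebra of $X$ is $\mathfrak{so}(V)$. The subalgebra $SH\subset H^*(X,\QQ)$ generated by $H^2$ is an irreducible submodule of multiplicity one. It is the summand of $\Sym^nV$ spanned by powers of isotropic vectors. For $x\in V$ we write $x^n$ for the projection of the $n$-th power to $SH$. Then $\beta^n$ is a multiple of the class of a point, and $(\alpha_0+\lambda+s\beta)^n$ is a nonzero multiple of $1+\lambda+\cdots$.

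The following is due to Taelman \cite{T} when there is no twist.

\begin{prop}\label{LLV}
Let $\Phi\colon D^b(X,B)\to D^b(Y,B')$ be an equivalence of marked twisted varieties. There is $g\in O(V)$, unique up to sign, such that conjugation by $\Phi^H$ acts on LLV algebras as conjugation by $g$. It is a Hodge isometry, and $\Phi^H$ acts on $SH$ as a multiple of $\Sym^ng$.
\end{prop}
We say that $\Phi$ \emph{induces} $g$ and $-g$.
\begin{proof}
Let $E$ be the kernel on $Z=X\times Y$. The twist is given by a locally constant cocycle, so the associated gerbe on $Z\times Z$ is canonically trivial near the diagonal. Hence Hochschild cohomology, Hochschild homology, the module structure and the universal Atiyah class are those of the untwisted variety. As in \cite[\S4]{Ca2}, a class $\xi\in HT^*(Z)=\bigoplus H^p(\wedge^qT_Z)$ acts on $E$ by $\xi\lrcorner\exp\At(E)$, and the class of $E$ in $HH_0(Z)$ is the trace of $\exp\At(E)$, that is $e^{B-B'}\ch(E)$.

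Since $\Phi$ is an equivalence, both maps
\begin{equation}\label{HH}
HH^*(X)\longrightarrow\Ext^*(E,E)\longleftarrow HH^*(Y)
\end{equation}
are bijective. If $\xi\in HH^2(X)$ and $\xi'\in HH^2(Y)$ have the same image, then $\xi-\xi'$ acts as zero on $E$, so it annihilates the class of $E$. After twisting by $\sqrt{\td}$, the action of $HH^*$ on $HH_*$ is contraction \cite{CRV}. Thus $e^{-B'}\Phi^He^B$ carries the operators of contraction with $HT^2(X)$ to those with $HT^2(Y)$. It also preserves the grading by $p-q$. The $\mathfrak{sl}_2$-triples formed from these operators and this grading generate the complex LLV algebra \cite[\S2]{T}.

So $\Phi^H$ identifies the LLV algebras. As $\dim V$ is odd, this identification comes from an isometry $g$. Compatibility with the grading shows that $g$ is a Hodge isometry, and the last assertion is Schur's lemma.
\end{proof}

\subsection{Deformation of a derived equivalence}
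We need a version of the semiregularity theorem of Buchweitz and Flenner \cite{BF} (see also \cite{Pe}) in which the manifolds are not projective and the twists are not torsion. For $g\in O(V)$ consider the complex manifold
$$Q_g=Q\cap\beta^\perp\cap(g^{-1}\beta)^\perp.$$
Let $\Phi$, $E$, $g$ be as above, and let $y_0\in Q_g$ be the period of $(X,B)$. For $y\in Q_g$ near $y_0$ we can write $y=[e^b\sigma_{X_y}]$ and $gy=[e^{b'}\sigma_{Y_y}]$. Here $X_y$, $Y_y$ are small deformations of $X$, $Y$, and $b\in B+\CC\bar\sigma_X$, $b'\in B'+\CC\bar\sigma_Y$ depend holomorphically on $y$.

\begin{prop}\label{deform}
For $y\in Q_g$ near $y_0$ there is a $(-b,b')$-twisted perfect complex on $X_y\times Y_y$ with Mukai vector $v(E)$, whose fibres $E_x$, $x\in X_y$, satisfy
$$\Ext^*(E_x,E_{x'})\simeq\Ext^*(\oo_x,\oo_{x'}).$$
If $y$ is algebraic, it is the kernel of an equivalence between twisted varieties with periods $y$ and $gy$.
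\end{prop}
\begin{proof}
Let $t$ be a coordinate on a polydisc in $Q_g$ centred at $y_0$, and let $d=\dim Z$. On the smooth manifold $Z$ we have complex structures and closed forms $c(t)$ representing $(-b,b')$, both holomorphic in $t$. Let $F_t$ be the Hodge filtration on forms and on cohomology.

\emph{Step 1.} We claim that
\begin{equation}\label{hodge}
e^{-c(t)}\ch(E)\in\textstyle\bigoplus_pF^p_tH^{2p}(Z,\CC).
\end{equation}
This means that $e^{-b'}\Phi^He^b$ respects the decreasing filtrations by $p-q$ on $H^*(X_y)$ and $H^*(Y_y)$. The operator $p-q$ lies in $\mathfrak{so}(V_\CC)$; it has eigenvalue $2$ on $\sigma$, eigenvalue $-2$ on another isotropic line, and vanishes on their orthogonal complement. Two such elements with the same $\sigma$ are conjugate under some $\tv(\sigma,x)$, so they define the same filtration on every representation. The claim follows, since $e^{-b'}ge^b$ maps the line of $\sigma_{X_y}$ to that of $\sigma_{Y_y}$.

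\emph{Step 2.} Represent $E$ by a bounded complex $(W,d_W)$ of twisted bundles, with a connection $\nabla$ extending $\bar\partial$. For $a\in A^{0,*}(\End W)$ of total degree one put
$$\Theta=(\nabla+d_W+a)^2+2\pi i\,c(t).$$
For small $t$ we can write $\Theta=\Theta_0+\Theta_1$ with $\Theta_0\in A^{0,*}(\End W)$ and $\Theta_1\in F^1_t$. We want to solve $\Theta_0=0$.

At $t=a=0$ we have $\Theta_0=0$, and $\Theta_1$ represents $\At(E)$ modulo $F^2$. The derivative of $\Theta_0$ in $a$ is $D=[\bar\partial+d_W,-]$, the differential of an elliptic complex computing $\Ext^*(E,E)$. By \eqref{HH} we have $\Ext^1(E,E)=0$, so the Laplacian is invertible in degree one. The implicit function theorem, applied to $D^*\Theta_0+DD^*a$, and elliptic regularity give a smooth $a(t)$, holomorphic in $t$, with $D^*\Theta_0=0$.

\emph{Step 3.} Suppose that $\Theta_0$ does not vanish identically for this $a(t)$. On some line through the origin, $\Theta_0=t^k\theta+O(t^{k+1})$ with $\theta\neq0$. We have $D^*\theta=0$, and $D\theta=0$ by the Bianchi identity. Hence $\theta$ is nonzero in $\Ext^2(E,E)$.

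The closed form $\str(\Theta^p)$ represents a multiple of the degree $2p$ part of \eqref{hodge}. Any harmonic form $u(0)$ of type $(d-p+1,d-p-1)$ extends to a continuous family of closed forms $u(t)\in F_t^{d-p+1}$. As $\str(\Theta_1^p)\wedge u(t)=0$ pointwise, \eqref{hodge} gives
$$0=\int_Z\str(\Theta^p)\wedge u(t)=p\,t^k\int_Z\str\bigl(\theta\,\Theta_1(0)^{p-1}\bigr)\wedge u(0)+o(|t|^k).$$
So the trace of $\theta\circ\exp\At(E)$ vanishes in $\bigoplus_q H^{q+2}(\Omega^q_Z)$. Therefore $\theta$ is orthogonal, under Serre duality, to all $\xi\lrcorner\exp\At(E)$ with $\xi\in HT^{d-2}(Z)$. These classes fill $\Ext^{d-2}(E,E)$ by \eqref{HH}, a contradiction.

\emph{Step 4.} We have obtained an antiholomorphic superconnection with square $-2\pi i\,c^{0,2}$ on the total space of the family. Adding local primitives of $2\pi i\,c^{0,2}$ makes it flat, so it defines a twisted perfect complex \cite{Bl}.

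Let $C$ be the complex with fibres $R\Hom(E_x,E_{x'})$ on the fibre square of the family $\{X_y\}$. The identity of $E$ gives a map $C^\vee\to\oo_\Delta$, which is an isomorphism for $t=0$. The support of its cone is proper over the polydisc, so it is an isomorphism for small $t$ (cf.\ \cite[\S2.2]{KK}). This gives the Ext groups. For algebraic $y$ we conclude by GAGA and the criterion of Bondal, Orlov and Bridgeland \cite[Theorem 3.2.1]{Ca1}.
\end{proof}

\subsection{Equivalences fixing the class of a point}
\begin{prop}\label{filtered}
If $g\beta\in\QQ\beta$, then $\Phi^H=\pm e^\lambda f$, where $\lambda\in H$ and $f$ is a parallel transport operator. In particular $g\in\pm P$. If $X=Y$ and $g=\pm1$, then $\lambda=0$ and $f$ is the action of an automorphism of $X$ which is trivial on $H^2$.
\end{prop}
\begin{proof}
Here $Q_g=Q\cap\beta^\perp$, so $Y_y$ and $b'$ can be varied independently. Take $Y_y$ very general. Every subvariety $S\subset Y_y$ is then trianalytic \cite{V2}, so it has even dimension $2j$ and $\int_S(\sigma\bar\sigma)^j\ne0$.

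Write $b'^{\,0,2}=c\bar\sigma$. Suppose that $S$, with $j>0$, is a component of the support of a twisted coherent sheaf. A resolution $\tilde S$ carries a twisted sheaf of positive rank. Its determinant shows that $c\bar\sigma$ pulls back to the $(0,2)$-part of a class $a\in H^2(\tilde S,\QQ)$. Hence
$$c\int_S(\sigma\bar\sigma)^j=\int_{\tilde S}a\,\sigma^j\bar\sigma^{j-1}.$$
Both integrals are periods over rational homology classes of $Y_y$, so $c$ lies in a countable set depending only on $Y_y$. We choose $c$ outside this set.

Now each $E_x$ has finite support, is simple and has no negative self-extensions. So it is a shifted skyscraper sheaf, and the deformed kernel is a shifted line bundle on the graph of a holomorphic map \cite[Lemma 4.5, Corollary 5.23]{H1}. This map is injective, hence an isomorphism $X_y\to Y_y$. Let $f$ be its action on cohomology. Then $\Phi^H\mp f$ raises degrees. Since $g$ preserves $\QQ\beta$, there is $\lambda\in H_\QQ$ such that $e^{-\lambda}g$, and thus $e^{-\lambda}\Phi^H$, commutes with the grading operator. So $\Phi^H=\pm e^\lambda f$.

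The class $\Phi^H(\sqrt{\td})=\pm e^\lambda\sqrt{\td}$ is the Mukai vector of a class in topological $K$-theory, so $\lambda$ is integral. In the last case $X_y=Y_y$, and automorphisms trivial on $H^2$ deform with the manifold \cite{HT}.
\end{proof}

\subsection{Translations}\label{transl}
Let $X$ be of Kummer type. The automorphisms trivial on $H^2$ form a group $\Gamma\rtimes\{\pm1\}$ with $\Gamma\simeq(\ZZ/N)^4$, which acts faithfully on $H^*(X,\QQ)$ \cite{BNS,HT,Og}. As $N\geq3$, the subgroup $\Gamma$ is characteristic. Put $\Gamma^*=\Hom(\Gamma,\ZZ/N)$.

Since $C^0(X,\CC^*)/\CC^*$ is a vector space, a topological line bundle of class $\lambda$ carries a projective action of $\Gamma$, unique up to conjugation. Its commutator is $\exp(2\pi i\,e_\lambda/N)$ for some $e_\lambda\in\wedge^2\Gamma^*$. If $X$ is the Kummer variety of an abelian surface $A$, then $\Gamma=H_1(A,\ZZ/N)$. In that case $e_\delta=0$, as the tautological bundle is linearised. For $\lambda\in\wedge^2H^1(A,\ZZ)$ the form $e_\lambda$ is the reduction of $\lambda$, by the rank one case of \eqref{comm} below; this also fixes our sign convention for commutators (cf.\ \cite{OG}). We obtain identifications
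$$\bar H:=H/(NH+\ZZ\delta)=\wedge^2\Gamma^*,\qquad\bar\Lambda:=\Lambda/(N\Lambda+\ZZ\tdel)=\wedge^{\rm even}\Gamma^*.$$
The second sends $(r,l,s)$ to $r+e_l+s\,\mathrm{vol}$, where $e_\lambda\wedge e_{\lambda'}=(\lambda,\lambda')\mathrm{vol}$. Both are compatible with parallel transport, because monodromy changes $\delta/2$ by elements of $NH+\ZZ\delta$. The group $G^\sharp$ acts on $\bar\Lambda$, and $G$ is the stabiliser of the line $(\ZZ/N)\beta$.

For an isotropic $x\in\Lambda$ of divisibility one, consider the solutions $(\gamma,\eta)\in\Gamma\oplus\Gamma^*$ of
\begin{equation}\label{spinor}
\iota_\gamma x=\eta\wedge x.
\end{equation}
They form a subgroup on which $\eta(\gamma)=0$, by the Clifford relation. Let $\Gamma(x)$ be its projection to $\Gamma$. Then $c_x(\gamma,\gamma')=\eta(\gamma')$ is a well defined alternating form on $\Gamma(x)$. Let $\tilde\Gamma(x)$ be the central extension of $\Gamma(x)$ by $\CC^*$ with commutator $\exp(2\pi i\,c_x/N)$. We denote by $D^b(X,B;x)$ the derived category of $\tilde\Gamma(x)$-equivariant twisted sheaves on which $\CC^*$ acts with weight one. It depends only on the line spanned by $x$ in $\bar\Lambda$. Note that
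\begin{equation}\label{shift}
\Gamma(\beta)=0,\qquad\Gamma(e^\lambda x)=\Gamma(x),\qquad c_{e^\lambda x}=c_x+e_\lambda.
\end{equation}

Finally, let $\Phi$ be an equivalence of marked twisted varieties. Proposition \ref{filtered}, applied to $\Phi\gamma_*\Phi^{-1}$ for the automorphisms $\gamma$ trivial on $H^2$, shows that $\Phi^H$ conjugates $\Gamma_X$ to $\Gamma_Y$. This defines
$$\rho(\Phi)\in GL(\bar H),$$
which is compatible with composition and depends only on $\Phi^H$. If $\Phi$ induces $e^\lambda h\in P$, then $\rho(\Phi)$ is the reduction of $h$, again by Proposition \ref{filtered}.

In $K3^{[n]}$-type we take $\Gamma$, $\bar H$ and $\rho$ to be trivial.

\section{Twisted derived equivalences given by vector bundles}\label{bundles}
In this section we construct the equivalences from which all the others will be obtained. Let $u,w\in\Lambda$ be primitive isotropic vectors with $(u,w)\ne0$, and let $M=\Lambda\cap(\QQ u+\QQ w)$. We call the pair $u,w$ \emph{regular} if
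\begin{enumerate}
\item[(R1)] for some prime $q$, the lattice $M\otimes\ZZ_q$ has no vector of square $-2$;
\item[(R2)] for each prime $p\mid2m$, the map $M/pM\to\Lambda/(p\Lambda+\ZZ\tdel)$ is injective.
\end{enumerate}
These conditions are $G^\sharp$-invariant, and they persist when $w$ is changed modulo a sufficiently divisible integer. By (R2), both vectors have divisibility one. A K\"ahler class is \emph{generic} if it is orthogonal to no nonzero class in $\Pic$.

\begin{prop}\label{bundle}
Let $g\in G^\sharp$ be a Hodge isometry between marked twisted varieties $(X,B)$ and $(X',B')$ such that the pair $\beta,g\beta$ is regular. Let $\kappa$ be a generic K\"ahler class on $X$ such that $\psi_g(\kappa)$ is K\"ahler. Then there is a $\tilde\Gamma(g\beta)$-equivariant twisted vector bundle $E$ on $X\times X'$ such that:
\begin{enumerate}
\item $E$ is the kernel of an equivalence $D^b(X,B)\to D^b(X',B';g\beta)$;
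\item the component $SH(X)\to SH(X')$ of $v(E)$ is a nonzero multiple of $\Sym^ng$;
\item the restrictions of $E$ to $X\times\{x'\}$ are $\kappa$-polystable.
\end{enumerate}
\end{prop}
Property (2) implies that $c_1(E)/\rk E$ is the class $(\mu,\mu')$ of \eqref{slopes}.

\begin{rem}\label{why}
In Kummer type, if $g\in G$ and the pair $\beta,g\beta$ is regular, then $g$ preserves $\ZZ\beta+N\Lambda$. The admissible isometry $\tv(\alpha,\tdel)$ does not. This is why we need $g\notin G$ and nontrivial groups $\Gamma(g\beta)$.
\end{rem}

\subsection{The initial bundle}
\begin{lem}\label{base}
Let $v=(r,l,s)$ be isotropic, with $l\in L$, $l^2>0$, $r>0$, $\gcd(r,s)=1$, and let the pair $\beta,v$ be regular. There are marked untwisted varieties $K$, $K'$, a Hodge isometry $g\in G^\sharp$ with $g\beta=v$, and an equivariant bundle $E$ on $K\times K'$ satisfying (1) and (2), such that:
\begin{enumerate}
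\item[(a)] $E$ is slope stable for a K\"ahler class $(\kappa_0,\psi_g\kappa_0)$ with $\kappa_0$ generic;
\item[(b)] the average of $c_2(\mathcal End\,E)$ over $\Gamma_{K'}$ is annihilated by $\mathfrak{so}(H_\QQ)$, acting diagonally through $\psi_g$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a marked K3 or abelian surface $A'$ of Picard rank one on which $l$ is algebraic. Let $A$ be the fine moduli space of stable sheaves with Mukai vector $v$. By (R1) they are slope stable bundles \cite[Lemma 1.2]{Yo}. The universal bundle $U$ gives an equivalence $\Phi_U\colon D^b(A)\to D^b(A')$. Its action $\varphi$ on Mukai lattices preserves the orientation, and has determinant one in the abelian case, where it comes from the spin group.

For K3 surfaces the lemma is Markman's construction on $A^{[n]}\times A'^{[n]}$, see \cite[\S\S5--8]{Mar1} and \cite[\S1.4]{MSYZ}; the isometry is computed in \cite[\S7]{Be}. From now on the surfaces are abelian and $K$, $K'$ are their generalised Kummer varieties. For certain $v$ with $\Gamma(v)=0$, such kernels were constructed in \cite{Ya,DWZ}.

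\emph{Step 1: a kernel on abelian varieties.} The bundle $U$ is simple and semihomogeneous on $A\times A'$ \cite{Mu1,Or2}. So it has a unitary connection with curvature $-2\pi i\,\Omega\cdot\mathrm{id}$ for a constant two-form $\Omega$, whose restriction to $A'$ is $\omega=l/r$. Let $R\subset A^N$ and $R'\subset A'^N$ be the kernels of the sum maps, and put
$$F=U^{\boxtimes N}|_{R\times R'},\qquad\Pi_0=H_1(A',\ZZ),\qquad\Pi=\tfrac1N\Pi_0.$$
For $u\in\Pi$ let $\tau_u$ be parallel transport along the segment $(u,\dots,u)$ in $A'^N$. The contraction of the curvature with this direction is pulled back by the sum map, so it vanishes on $R\times R'$. Hence $\tau_u$ is a holomorphic automorphism of $F$ covering translation by $u\in\Pi/\Pi_0=\Gamma$. It commutes with the symmetric group $S_N$, and the holonomy of a parallelogram gives
\begin{equation}\label{comm}
[\tau_u,\tau_{u'}]=\exp\bigl(2\pi iN\omega(u,u')\bigr).
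\end{equation}

Let $\Pi_1=\{u\in\Pi:N\omega(u,\Pi_0)\subset\ZZ\}$. The pairs $(Nu,N\iota_u\omega)$, $u\in\Pi_1$, are the integral solutions of \eqref{spinor} for $x=v$. They surject onto the solutions modulo $N$: at each prime $r$ or $s$ is a unit, and the solutions form a graph over $\gamma$ or over $\eta$. So the image of $\Pi_1$ in $\Gamma$ is $\Gamma(v)$, and \eqref{comm} induces $c_v$ on it.

Write $U^a$, $F^a$ for the fibres over points of $A'$, $R'$. We claim that for $a,b\in R'$ the bundle $\mathcal Hom(F^a,F^b)$ is a sum of flat line bundles, the trivial ones being spanned by the $\tau_u$ with $a+u=b$. Indeed, for $a,b\in A'$ the bundle $\mathcal Hom(U^a,U^b)$ is flat unitary, hence a sum of flat line bundles. Transport along $u\in\operatorname{Lie}A'$ identifies $U^{a+u}$ with $U^a\otimes z(u)$, for a homomorphism $z\colon\operatorname{Lie}A'\to\Pic^0A$. The $U^a$ are pairwise non-isomorphic, so $z$ has discrete kernel and is surjective. If $z(u)$ is a summand, stability gives $U^b\simeq U^{a+u}$. So $b=a+u$, and this summand occurs once and is spanned by transport along $u$. The claim follows, because $z_1\boxtimes\dots\boxtimes z_N$ is trivial on $R$ exactly when $z_1=\dots=z_N$.

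The unitary operators $\tau_u$, $u\in\Pi_0$, span a semisimple subalgebra of $\End F$. Let $\epsilon$ be a minimal self-adjoint idempotent of it, and put $F_\epsilon=\epsilon F$. The $\tau_u$ with $u\in\Pi_1$ commute with $\epsilon$, and those with $u\in\Pi_0\cap\Pi_1$ act on $F_\epsilon$ by scalars. So $F_\epsilon$ is $S_N\times\tilde\Gamma(v)$-equivariant. If $u\notin\Pi_0+\Pi_1$, then by \eqref{comm} $\tau_u$ fails to commute with some $\tau_{u'}$, $u'\in\Pi_0\cap\Pi_1$, and hence $\epsilon\tau_u\epsilon=0$.

By the claim, the $F^a_\epsilon$ are simple, and $\Ext^*(F_\epsilon^a,F_\epsilon^b)=0$ unless $b-a\in\Gamma(v)$. Thus $F_\epsilon$ descends to a twisted bundle on $R\times R'/\Gamma(v)$ which is the kernel of an equivalence, in either direction \cite[Theorem 3.2.1]{Ca1}. In particular the $F_\epsilon^a$ span $D^b(R)$. For any other minimal idempotent $\epsilon'$ we therefore have $\epsilon'\tau_u\epsilon\neq0$ for some $u$. The bundles $F_\epsilon$ are simple and projectively flat, hence stable. So $F$ is, $S_N$-equivariantly, a direct sum of $\Gamma$-translates of $F_\epsilon$.

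\emph{Step 2: the bundle $E$.} Let $R\xleftarrow{p}I\xrightarrow{q}K$ be the isospectral correspondence. The map $q$ is finite and flat, and $\Psi=(q_*p^*)^{S_N}\colon D^b_{S_N}(R)\to D^b(K)$ is an equivalence whose inverse has as kernel a line bundle on $I$ (\cite{BKR,Ha}, see \cite[\S2]{DWZ}). The correspondence is $\Gamma$-equivariant. An equivariant kernel of an equivalence induces an equivalence of equivariant categories \cite{Pl}, so
$$\Psi'\circ(\sgn\otimes\Phi_{F_\epsilon})\circ\Psi^{-1}\colon D^b(K)\to D^b(K',0;v)$$
is an equivalence. Its kernel $E$ is the invariant part of the direct image of a bundle under $q\times q'$, so it is locally free. This gives (1).

\emph{Step 3: the isometry.} The same formula with $U^{\boxtimes N}$ gives an equivalence $\tilde\Phi\colon D^b(A^{[N]})\to D^b(A'^{[N]})$. The restriction $\tilde E$ of its kernel to $K\times K'$ is a sum of $\Gamma$-translates of $E$. We have $H^*(A^{[N]})=H^*(A)\otimes H^*(K)^\Gamma$, so the LLV algebra of $A^{[N]}$ is the sum of the non-isomorphic simple algebras $\mathfrak{so}(4,4)$ and $\mathfrak{so}(V)$. Taelman's theorem \cite[Theorem A]{T} holds for all projective holomorphic symplectic varieties. So $\tilde\Phi^H$ intertwines the actions of $\mathfrak{so}(V)$ through some $g\in O(V)$, and on $H^*(A)\otimes SH$ it has the form $f\otimes\Sym^ng$.

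The correspondence $v(\tilde E)$ is $i'^*\tilde\Phi^Hi_*$, where $i$, $i'$ are the inclusions of $K$, $K'$. It intertwines the two actions as well, and it is nonzero on the class of a point. This gives (2). Moreover, the class $e^{-\mu-\mu'}v(\tilde E)$ intertwines the actions of $\mathfrak{so}(H_\QQ)$ through $\psi_g$, which gives (b).

It remains to compute $g$. Say that a class on $A^{[N]}$ has type $x\in V$ if its component in $H^*(A)\otimes SH$ is a nonzero element of $H^*(A)\otimes x^n$. Then $\tilde\Phi^H$ sends type $x$ to type $gx$. For an equivariant bundle $W$ on $A^N$, the coefficient of $\delta$ in $c_1(\Psi W)$ is minus the rank of the $(-1)$-eigenbundle of a transposition along its fixed locus.

Let $J\colon H^*(A^N)\to H^*(A^{[N]})$ be the transform of $q_*p^*$. It commutes with multiplication by $e^\lambda$ for $\lambda\in H^2(A,\QQ)$, and $\tilde\Phi^HJ=J'\varphi^{\otimes N}$. The image $J'(v^{\otimes N})$ of a point has the isotropic type $g\beta$, and $c_1/\rk=l/r-\delta/2$. So its type is $v$. Multiplying by $e^\lambda$, we see that $J'(x^{\otimes N})$ has type $x$ for every isotropic $x\in H^{\rm even}(A',\QQ)=\tdel^\perp$ of nonzero rank. This statement is topological, so it holds on $A$ too. Hence $gx$ is proportional to $\varphi x$ on a Zariski dense set of isotropic vectors. After a change of sign, $g=\varphi$ on $\tdel^\perp$ and $g\tdel=\varepsilon\tdel$ with $\varepsilon=\pm1$.

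Let $\mathcal L$ be a line bundle on $A$, so ample that $\Phi_U\mathcal L$ is a bundle, of rank $k$ say. The line bundle $\Psi(\mathcal L^{\boxtimes N})$ has type $e^{c_1(\mathcal L)}(\alpha_0+\frac N4\beta)=v(\mathcal L)+\tdel/2$ by \cite[Proposition 3.4]{Be}. Its image is $\Psi'(\sgn\otimes(\Phi_U\mathcal L)^{\boxtimes N})$. Comparing the coefficients of $\delta$ in $c_1/\rk$ gives $-\frac12+\frac{\varepsilon}{2k}=-\frac{k+1}{2k}$. Thus $\varepsilon=-1$. It follows that $g\in G^\sharp$ is a Hodge isometry with $g\beta=v$ and $\psi_g\delta=\delta$.

\emph{Step 4: stability.} Let $h$ be the nef class on $K$ induced by the polarisation of $A$. Then $\psi_gh$ is a positive multiple of the analogous class on $K'$. Over the locus where $S_N\times S_N$ acts freely, whose complement in $R\times R'$ has codimension two, $E$ pulls back to $\bigoplus_{\pi\in S_N}(\pi\times1)^*F_\epsilon$. The summands are stable of equal slope. They have different first Chern classes, since the mixed part of $\Omega$, which is the differential of $z$, is nondegenerate. They are permuted transitively, so $E$ is stable for the nef class $(h,\psi_gh)$.

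Choose a rational $c>0$ such that $h-c\delta$ and its image $\psi_gh-c\delta$ are ample. The slopes of subsheaves for $(h,\psi_gh)$ form a discrete set, and their slopes for mixed products of the nef and the ample class are bounded above. So (a) holds for $\kappa_0=h+t(h-c\delta)$ with $t>0$ small and irrational.
\end{proof}

\subsection{Deformation along twistor paths}
\begin{proof}[Proof of Proposition \ref{bundle}]
Multiplying $g$ on either side by an element of $\pm P$ amounts to changing markings and tensoring with smooth line bundles. By \eqref{shift} this does not affect the statement.

Write $M=\ZZ\beta\oplus\ZZ(r_0,l_0+k\delta,0)$ with $l_0\in L$. A prime dividing $r_0$ and $l_0$ divides neither $k$, by primitivity, nor $2m$, by (R2). After applying some $e^\lambda$, $\lambda\in L$, the divisibility of $l_0$ divides $r_0$. Then $l_0+k\delta$ has divisibility one, and Eichler's criterion moves it into $L$. So we may assume $g\beta=(r,l,s)$ with $r>0$ and $l\in L$. A further $e^\lambda$, chosen by the Chinese remainder theorem and with $\lambda^2\gg0$, gives $\gcd(r,s)=1$ and $l^2>0$. As $P$ is the stabiliser of $\beta$, we may assume that $g$ is the isometry of Lemma \ref{base}.

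We now follow \cite[\S5]{Mar1} and \cite[\S2.2]{KK}, keeping track of the group. Join $K$ to $X$ by a chain of twistor lines with trivial Picard groups at the nodes, the first line given by $\kappa_0$ and the last by $\kappa$. Applying $\psi_g$ to the K\"ahler classes gives a chain starting at $K'$. By the Torelli theorem at the last node, its last line is that of $(X',\psi_g\kappa)$.

Suppose that $E$ is stable and equivariant at the beginning of one of the diagonal lines. It has a Hermite--Einstein connection \cite{Per}, which is unique once the trace of the curvature is harmonic, and hence invariant. The polystable bundle $\bigoplus_{\gamma\in\Gamma}\gamma^*\mathcal End\,E$ has $SU(2)$-invariant $c_1$ and $c_2$ by (b). By \cite{V1} it is hyperholomorphic, so the trace free curvature of $E$ is $SU(2)$-invariant. The same connection therefore makes $E$ an equivariant $(\mu,\mu')$-twisted bundle at each point of the line, with polystable restrictions to the fibres. It is stable there, since the connection is irreducible. At a node every subsheaf has the same $c_1/\rk$ as $E$. So $E$ has no subsheaf of intermediate rank, it is stable for all K\"ahler classes, and we can continue. We reach a bundle on $X\times X'$ with the twist $(-B,B')$, satisfying (2) and (3).

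Along each line, $\mathcal Hom(E_{x_1},E_{x_2})$ is a $\Gamma(g\beta)$-equivariant hyperholomorphic bundle on the second factor. The dimensions of its cohomology groups are constant \cite[Corollary 8.1]{V1}, hence so are those of their invariant parts. Thus, as on $K\times K'$, the objects $E_x$ of $\mathcal D=D^b(X',B';g\beta)$ are simple and pairwise orthogonal. The category $\mathcal D$ is a direct factor of the derived category of a smooth projective Deligne--Mumford stack, so it embeds in that of a smooth projective variety \cite{BLS}. The Bondal--Orlov criterion therefore applies, and $E$ defines a fully faithful functor.

The Serre functor of $\mathcal D$ is $[2n]$, so the image is a direct factor of $\mathcal D$. The structure sheaf of a free orbit is indecomposable and receives a nonzero map from $E_x$, so it lies in this factor. Hence no nonzero vector bundle lies in the complementary factor. As vector bundles generate $\mathcal D$, this proves (1).
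\end{proof}

\section{Construction of derived equivalences}\label{exist}
In this section we prove that admissible Hodge isometries are induced by equivalences.

\subsection{Choosing auxiliary isometries}
\begin{lem}\label{position}
Let $(X,B)$ be a marked twisted variety with period $y$, and let $k\geq1$.
\begin{enumerate}
\item Let $w_1,\dots,w_j\in V$ be nonzero isotropic vectors, each of them orthogonal to $y$ or not orthogonal to $\beta$. There is $f\in G$ with $fy=y$, $f\equiv1\bmod k$ and $(f^{\pm1}\beta,w_i)\ne0$ for all $i$.
\item Let $g\in G^\sharp$ be a Hodge isometry from $(X,B)$ to $(X',B')$, and let $\kappa\in\Pic(X)_\RR$ lie in the positive cone. There is a Hodge isometry $g'\in G^\sharp$ between them with $g'\equiv g\bmod k$, $(g'\beta,\beta)\ne0$ and $\psi_{g'}(\kappa)$ K\"ahler.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Take $f=\tv(e^B\alpha_0,ce^B\lambda)$ with $\lambda$ ample. For $w=e^B(r\alpha_0+l+s\beta)$ we have
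$$(f\beta,w)=-r+c(\lambda,l)-c^2s\lambda^2/2.$$
This polynomial in $c$ is nonzero: otherwise $r=s=0$, and $l\in\Pic(X)_\QQ$ is isotropic and orthogonal to $\lambda$, so $w=0$. We take $c$ large and divisible.

(2) Choose $f$ as in (1) for the vectors $\beta$ and $g^{-1}\beta$. Put $g_j=gf^{-1}e^{jkh}f$, with $h\in\Pic(X)$ in the positive cone. For $\nu^2>0$ let $R_\nu(x)=2(x,\nu)\nu/\nu^2-x$. If $\iota$ exchanges $\alpha_0$ and $\beta$ and fixes $H$, then $\psi_{\iota e^\nu\iota}=R_\nu$. Hence, for $j\gg0$, we have $(g_j\beta,\beta)\neq0$ and
$$\psi_{g_j}=\psi_{gf^{-1}}\circ R_{jkh+\nu_0}\circ\psi_f$$
for a fixed class $\nu_0$. This tends to $\psi_{gf^{-1}}R_h\psi_f$. On the hyperbolic space of $\Pic(X)_\RR$, the map $R_h$ is the symmetry with centre $h$. It suffices to take $h$ close to the midpoint of $\psi_f(\kappa)$ and $\psi_{gf^{-1}}^{-1}(\kappa')$, with $\kappa'$ ample on $X'$.
\end{proof}

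\begin{lem}\label{cusp}
Let $y\in Q\cap\beta^\perp$ be algebraic.
\begin{enumerate}
\item There is $w'\in\Lambda_y$ such that the pair $\beta,w'$ is regular.
\item If $\dim T(y)=2$ and $w\in\Lambda_y$ is isotropic of divisibility one, there is $w'\in\Lambda_y$ such that both pairs $\beta,w'$ and $w,w'$ are regular.
\end{enumerate}
\end{lem}
\begin{proof}
The quadric of isotropic lines in $\Lambda_y\otimes\QQ$ has a rational point, so it satisfies weak approximation. It is enough to find nonempty open conditions on $w'$, at finitely many primes, which imply regularity. Note that a general plane through $\beta$ contains a second isotropic line.

Choose $z\in\Lambda_y\cap\beta^\perp$ with $z^2>0$, and a large prime $q$ modulo which $-2z^2$ is not a square. If $M$ reduces modulo $q$ to the span of $\beta$ and $z$, then (R1) holds. In (2) we do the same for $w$ at another prime.

Let $p\mid2m$. As $\rk\Lambda_y\geq3$, some $z_p\in\Lambda_y$ is independent of $\beta$ and $\tdel$ modulo $p$. For (1) we ask that $M$ reduce to the span of $\beta$ and $z_p$. In (2), the space $\Lambda_y/p$ has dimension at least $7$ and codimension $2$ in $\Lambda/p$, so its radical has dimension at most $3$. Thus $\Lambda_y\otimes\ZZ_p$ has an even unimodular summand of rank at least $4$. Its reduction embeds in $\Lambda/(p\Lambda+\ZZ\tdel)$ and contains more than two isotropic lines, all of which lift by Hensel's lemma. We ask that $w'$ reduce to one whose image differs from the lines of $\beta$ and $w$.
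\end{proof}

\subsection{Birational models and maximal Picard rank}
\begin{lem}\label{two}
Let $g\in G$ and $h\in G^\sharp$ be Hodge isometries from $(X,B)$ to $(Y,B')$ and to $(X',B'')$ respectively. Assume that $h$ and $hg^{-1}$ both satisfy the hypotheses of Proposition \ref{bundle}. Then $g$ is induced by an equivalence.
\end{lem}
\begin{proof}
As $g\in G$, the vectors $h\beta$ and $hg^{-1}\beta$ span the same line in $\bar\Lambda$. So Proposition \ref{bundle} gives equivalences $\Phi_1$, $\Phi_2$ from $D^b(X,B)$, $D^b(Y,B')$ to the same category, with kernels $E_1$, $E_2$. Let $\Phi=\Phi_2^{-1}\Phi_1$ induce $g'$. Forgetting the group action in $\Phi_2\Phi=\Phi_1$, we get $v(E_2)\circ\Phi^H=v(E_1)$ as correspondences. So $\Sym^n(hg^{-1}g')$ and $\Sym^nh$ are proportional on $SH$, and $g'=\pm g$.
\end{proof}

The next statement refines the main theorems of \cite{MSYZ,DWZ}.

\begin{prop}\label{birat}
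If two marked twisted varieties have the same period, the identity of $V$ is induced by an equivalence between them.
\end{prop}
\begin{proof}
We may assume that their K\"ahler cones are adjacent. Let $\kappa\in\Pic_\RR$ be a point of the positive cone lying in both closures. Take $w'$ from Lemma \ref{cusp}(1) and $h\in G^\sharp$ with $hw'=\beta$. The image of the period under $h$ is the period of a twisted variety $(X',B'')$, and the pair $\beta,h\beta$ is regular. By Lemma \ref{position}(2) we can change $h$, keeping these properties, so that $\psi_h(\kappa)$ is K\"ahler. Then $\psi_h$ sends generic classes of both cones near $\kappa$ to K\"ahler classes, and Lemma \ref{two} applies with $g=1$.
\end{proof}

We say that $g$ is \emph{realised at} an algebraic point $y\in Q_g$ if it is induced by an equivalence between marked twisted varieties with periods $y$ and $gy$. By Proposition \ref{birat}, the choice of these varieties does not matter, and changing them does not affect $\rho$. Elements of $P$ are realised at every algebraic point of $Q\cap\beta^\perp$, by changing the marking and tensoring with a smooth line bundle.

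\begin{prop}\label{maximal}
Every $g\in G$ is realised at every $y\in Q_g$ with $\dim T(y)=2$.
\end{prop}
\begin{proof}
Apply Lemma \ref{cusp}(2) to $w=g^{-1}\beta$, and choose $h\in G^\sharp$ with $hw'=\beta$. Take $(X',B'')$ with period $hy$, and a generic K\"ahler class on it. Its preimages under $\psi_h$ and $\psi_{hg^{-1}}$ are K\"ahler on suitable marked twisted varieties with periods $y$ and $gy$. Now Lemma \ref{two} applies.
\end{proof}

\subsection{Arbitrary Picard rank}
Let $g\in O(V)$ with $(g\beta,\beta)\neq0$. The orthogonal complement $W$ of $\beta$ and $g^{-1}\beta$ has signature $(3,b_2-3)$, and $Q_g$ is the space of oriented positive planes in $W_\RR$. Let $P_0$ be the kernel of $P\to GL(\bar H)$. Then
$$\Sigma=P_0\cap g^{-1}P_0g$$
is an arithmetic subgroup of $O(W)$. We use the following consequence of Ratner's theorem \cite[\S2.3]{V3}. If the plane $y$ contains no nonzero rational vector, then $\Sigma y$ is dense in $Q_g$. If it contains exactly one rational line, the closure of $\Sigma y$ contains all positive planes through that line. In particular, every orbit closure contains a rational plane.

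\begin{prop}\label{ergodic}
Suppose that $(g\beta,\beta)\ne0$ and that $g$ is realised at $y_0$ by $\Phi$. If $y\in Q_g$ is algebraic and $y_0\in\overline{\Sigma y}$, then $g$ is realised at $y$ by an equivalence $\Phi'$ with $\rho(\Phi')=\rho(\Phi)$.
\end{prop}
\begin{proof}
By Proposition \ref{deform}, $g$ is realised at $fy$ for some $f\in\Sigma$, with the same action on cohomology as $\Phi$. We compose with equivalences realising $f$ and $gf^{-1}g^{-1}$, which both lie in $P_0$.
\end{proof}

\begin{thm}\label{suff}
Every $g\in G$ is realised at every algebraic $y\in Q_g$.
\end{thm}
\begin{proof}
Writing $g=(gf^{-1})f$ with $f$ from Lemma \ref{position}(1), we reduce to the case $(g\beta,\beta)\neq0$. The closure of $\Sigma y$ contains a rational plane, so Propositions \ref{maximal} and \ref{ergodic} apply.
\end{proof}

\section{Isometries induced by derived equivalences}\label{necess}
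In this section we complete the proof of Theorem \ref{main1}. Let $\hat G\subset O(V)$ be the set of all isometries induced by equivalences of marked twisted varieties. Every $Q_g$ contains a rational plane, so $G\subset\hat G$ by Theorem \ref{suff}. We have to prove equality.

\begin{lem}\label{group}
The set $\hat G$ is a group, in which the stabiliser of $\QQ\beta$ is $\pm P$. There is a homomorphism $\rho\colon\hat G\to GL(\bar H)$ sending $\pm e^\lambda h\in\pm P$ to the reduction of $h$.
\end{lem}
\begin{proof}
Let $\mathcal R$ be the set of pairs $(g,\rho(\Phi))$ with $\Phi$ inducing $g$. Let $\mathcal R^*$ be the subset where $(g\beta,\beta)\ne0$. Both are closed under inversion. We denote pairs by their first entries.

Let $a,b\in\mathcal R^*$. The orthogonal complement of $\beta$, $b^{-1}\beta$ and $(ab)^{-1}\beta$ contains a rational subspace of signature $(2,1)$. A very general positive plane $y$ in it is algebraic and contains no nonzero rational vector. By Proposition \ref{ergodic}, $b$ is realised at $y$ and $a$ is realised at $by$. So $ab\in\mathcal R$.

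Now let $a\in\mathcal R$ be realised at $y$, and let $b\in\mathcal R^*$. Take $f$ from Lemma \ref{position}(1) for the vectors $\beta$, $a^{-1}\beta$ and $b\beta$, and realise it at $y$ by Theorem \ref{suff}. Then $f$ and $af$ lie in $\mathcal R^*$, and so does $f^{-1}b$ by the first case. Thus $a=(af)f^{-1}\in\mathcal R^*\mathcal R^*$ and $ab=(af)(f^{-1}b)\in\mathcal R$. It follows that $\mathcal R$ is a group. Proposition \ref{filtered} shows that $\mathcal R\to\hat G$ is injective and gives the remaining assertions.
\end{proof}

\begin{prop}\label{upper}
We have $\hat G=G$.
\end{prop}
\begin{proof}
By Lemma \ref{group} it suffices to show that every $w\in\hat G\beta$ lies in $G\beta$. The same lemma shows that
$$H_w=\{x\in w^\perp/\QQ w:\tv(w,x)\in\hat G\}$$
is a lattice isometric to $H$, and that these transvections lie in $\ker\rho$. Let $w_0=cw$, with $c\in\QQ_{>0}$, be primitive in $\Lambda'$. For $x\in\Lambda'\cap w^\perp$ we have $\tv(w_0,x)\in G$. Hence
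\begin{equation}\label{incl}
cx\in H_w\quad\text{and}\quad\tv(w_0,x)\in\ker\rho\qquad\text{for all }x\in\Lambda'\cap w^\perp.
\end{equation}
Let $U_1,U_2,U_3\subset L$ be orthogonal hyperbolic planes with standard bases $e_i,f_i$. After applying a monodromy operator, the $L$-component $l_0$ of $w_0$ lies in $U_3$. Let $L_1\subset L$ be the orthogonal complement of $U_3$. By Lemma \ref{group},
\begin{equation}\label{level}
\tv(e_1,ae_2)\in\ker\rho\quad\Longrightarrow\quad a\in N\ZZ.
\end{equation}

\emph{Step 1: $l_0\in NL$.} By \eqref{incl} we have $\tv(e_1,w_0)\in\ker\rho$. For $z\in U_3$, the element $\tv(e_2,z)$ fixes $e_1$ and sends $w_0$ to $w_0+(z,l_0)e_2$. Taking the commutator gives $\tv(e_1,(z,l_0)e_2)\in\ker\rho$. So $N\mid(z,l_0)$ by \eqref{level}.

\emph{Step 2: $c=1$.} The group generated by the integral transvections of $L_1$ lies in $G$ and fixes $w$. By Eichler's criterion it acts irreducibly on $L_1/p$ for each prime $p$. Hence $H_w\cap(L_1)_\QQ=c'L_1$ for some $c'>0$, and $c\in c'\ZZ$.

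Write $c'w=a\alpha+x$ with $x=(0,l,s)$. We have $\tv(e_1,c'w)\in\ker\rho$. Its commutator with $e^{e_2}$ is $\tv(e_1,ae_2)$, so $a\in N\ZZ$ and $\tv(e_1,a\alpha)\in G$. Then $\tv(e_1,x)\in\hat G$ fixes $\beta$, so it lies in $P$. Applying it to $f_1$ shows that $x\in\Lambda$. Thus $c'w\in\Lambda'$, and $c'=c$.

So $cL_1$ is a primitive sublattice of $H_w$; in particular $c$ is an integer. Suppose that a prime $p$ divides $c$. Then $cL_1$ gives a totally isotropic subspace of dimension $b_2-3$ in $H_w/p$, a space of dimension $b_2$ whose radical has dimension at most one. For $b_2=23$ this is impossible. For $b_2=7$ the radical must be a line contained in that subspace, which contradicts the irreducibility of $L_1/p$.

\emph{Step 3: the divisibility.} Let $D$ be the divisibility of $w$ in $\Lambda'$. It is a multiple of $N$ by Step 1. The lattice $(\Lambda'\cap w^\perp)/\ZZ w$ has discriminant $2mN^2/D^2$. By \eqref{incl} it is contained in $H_w$, which has discriminant $2m$. Therefore
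\begin{equation}\label{equal}
D=N,\qquad H_w=(\Lambda'\cap w^\perp)/\ZZ w.
\end{equation}
In $K3^{[n]}$-type, $w$ has divisibility one, and we conclude by Eichler's criterion.

\emph{Step 4: Kummer type.} Now $w=(Nr,Nl+k\delta,s)$ with $l\in L$ and $rs+k^2=Nl^2/2$. Suppose that a prime $p$ divides $N$ and $s$. Then $p\mid k$, so $w/p\in\Lambda$, and $p\nmid r$ because $w$ is primitive in $\Lambda'$. The vector $x=r\tdel-2k\beta\in\Lambda'$ is orthogonal to $w$ and satisfies $(x,\Lambda')\subset N\ZZ$. So $\tv(w/p,x)$ preserves $\Lambda'$ and lies in $G$. By \eqref{equal} we get $x/p+aw\in\Lambda'$ for some $a\in\QQ$. The coefficients of $\alpha$ and $\tdel$ give $ar\in\ZZ$ and $r/p+ak\in\ZZ$, which is impossible at $p$.

Hence $s$ is prime to $N$. The divisibility of $w$ in $\Lambda$ divides both $s$ and $D=N$, so it is one, and $w=h\beta$ for some $h\in G^\sharp$. As $w=s\beta$ in $\bar\Lambda$, we have $h\in G$.
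\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Choose markings as in Section \ref{lattices}. An induced isometry is a Hodge isometry by Proposition \ref{LLV}, and it is admissible by Proposition \ref{upper}. The converse is Theorem \ref{suff}.
\end{proof}

\section{Derived equivalent $K3^{[2]}$-type manifolds of any Picard rank}\label{fourfolds}
In this section $X$ and $Y$ are marked untwisted varieties of $K3^{[2]}$-type. Let $S=\Lambda\cap T_X^\perp$. This lattice is indefinite of rank at least $3$. It contains $\beta$ and
$$a=(2,\delta,0)=2\alpha_0+\beta/2,\qquad a^2=(a,\beta)=-2.$$
The vector $a$ has divisibility $2$. So $\Lambda=\ZZ a\oplus a^\perp$, where $a^\perp$ is even unimodular and contains $T_X$ and $T_Y$ as primitive sublattices. The reflection $s_a$ in $a$ lies in $G$.

\begin{proof}[Proof of Theorem \ref{main2}]
Clearly (3) implies (2), and (2) implies (1) by \cite{Be} or Theorem \ref{main1}. Let $\varphi\colon T_X\to T_Y$ be a Hodge isometry. We prove (3).

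\emph{Step 1: an admissible isometry.} By Witt's theorem, over $\QQ$ and for even unimodular lattices over $\ZZ_p$ \cite[\S4]{Kn}, $\varphi$ extends to $g_0\in O(V)$ and to $g_p\in O(\Lambda\otimes\ZZ_p)$. We take $g_p=g_0$ for almost all $p$. The elements $k_p=g_0^{-1}g_p$ form an adelic point of $O(S_\QQ)$.

Let $\mathsf d(u)$ multiply $\beta$ by $u$, divide $\alpha_0$ by $u$ and fix $H$. It has determinant one and spinor norm $u$. For $u\in\ZZ_p^*$ it preserves $\Lambda\otimes\ZZ_p$, because $\Lambda=\ZZ\alpha+H+\ZZ\beta$ and
$$\mathsf d(u)\alpha=u^{-1}\alpha+\frac{u^{-1}-1}2\,\delta+\frac{u^{-1}-u}4\,\beta.$$
Multiply some $g_p$ on the right by $s_a$, then $g_0$ by a rational $\mathsf d(u)$, and then each $g_p$ by some $\mathsf d(u_p)$ with $u_p\in\ZZ_p^*$. In this way all $k_p$ acquire determinant one and trivial spinor norm. Strong approximation for $\mathrm{Spin}(S_\QQ)$ \cite{Kn} gives $k\in SO(S_\QQ)$ such that $g=g_0k$ preserves $\Lambda$. If $g$ reverses the orientation, we compose it with the Hodge isometry which is $-1$ on $H$ and fixes $\alpha_0$ and $\beta$. We obtain a Hodge isometry $g\in G$.

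\emph{Step 2: condition (R2).} We may replace $w=g^{-1}\beta$ by its image under any admissible Hodge isometry of $X$. By Lemma \ref{position}(1), followed by some $e^\lambda$, we can assume $w\notin\QQ a+\QQ\beta$. Suppose that (R2) fails for the plane spanned by $\beta$ and $w$. Then $w\equiv\beta$ modulo $2\Lambda+\ZZ\tdel=2\Lambda+\ZZ a$.

If $(\beta,S)=\ZZ$, choose an isotropic $u\in S$ with $(u,\beta)=-1$, and a primitive $x\in S$ orthogonal to $u$ and $\beta$. Either $x\notin2\Lambda+\ZZ a$, or $x^2/2$ is odd. In both cases $\tv(u,x)\beta=\beta+x+\frac{x^2}2u$ is not congruent to $\beta$. So $\tv(u,x)w$ satisfies (R2).

Otherwise $S=(\ZZ a+\ZZ\beta)\oplus\Pic(X)$. Write $w=ia+j\beta+z$ with $0\neq z\in\Pic(X)$, so that $i(i+2j)=z^2/2$. In terms of $2$-adic valuations, failure of (R2) means $v_2(z)>v_2(i)$, and this implies $v_2(i+2j)>v_2(i)$. The reflection $s_a$ exchanges $i$ and $-(i+2j)$ and keeps $z$. So $s_aw$ satisfies (R2).

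\emph{Step 3: the bundle.} Take a large prime $q$ as in the proof of Lemma \ref{cusp}. The spinor kernel of $SO(S\otimes\ZZ_q)$ is transitive on isotropic lines. By strong approximation we can therefore arrange (R1) and $(w,\beta)\neq0$, using an isometry which is $2$-adically close to the identity. The pair $\beta,g\beta$ is then regular.

Choose a generic K\"ahler class $\kappa\in\Pic(X)_\RR$. By Lemma \ref{position}(2) we may assume that $\psi_g(\kappa)$ is K\"ahler. Proposition \ref{bundle} gives a vector bundle $E$ on $X\times Y$ which is the kernel of an equivalence. Its fibres over the points of $Y$ are simple and $\kappa$-polystable, hence stable. Stability is open and $Y$ is compact, so they are all stable for a rational ample class near $\kappa$. Since $E$ defines an equivalence, the classifying map from $Y$ to the moduli space is injective, and bijective on tangent spaces. As $Y$ is smooth and proper, it is an isomorphism onto a connected component.
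\end{proof}

We can now extend the count of \cite[Theorem 1.2]{KK} to all degrees. Let $\tau(d)$ be the number of prime divisors of $d$, with $\tau(1)=1$.

\begin{cor}\label{count}
Let $X$ be a projective fourfold of $K3^{[2]}$-type, of Picard rank one and degree $2d$, and assume that $\pm1$ are the only Hodge isometries of $T_X$. The number of Fourier--Mukai partners of $X$ of $K3^{[2]}$-type is $2^{\tau(d)}$ if the polarisation has divisibility $1$ and $d\equiv0,1,5\bmod8$. In all other cases it is $2^{\tau(d)-1}$.
\end{cor}
\begin{proof}
The discriminant of $T_X$ is $4d$ in divisibility $1$, and it is the odd number $d$ in divisibility $2$. So all partners have the same degree and divisibility. By Theorem \ref{main2} and the Torelli theorem, they correspond to the gluings of $T_X$ with $\langle2d\rangle$, up to sign.

In divisibility $2$ the gluings are the $2^{\tau(d)}$ solutions of $u^2\equiv1\bmod d$. In divisibility $1$ they are the pairs $(u,\varepsilon)\in\ZZ/2d\times\{0,1\}$ with $u^2+\varepsilon d\equiv1\bmod4d$. For $d>1$ there are $2^{\tau(d)}$ pairs with $\varepsilon=0$. There are as many with $\varepsilon=1$ if $d\equiv0,1,5\bmod8$, and none otherwise. The sign acts freely for $d>1$. For $d=1$ there are two pairs, and it acts trivially.
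\end{proof}

\section{Summary}\label{summary}
Theorem \ref{main1} solves Problem \ref{prob} for the two infinite series, for all Brauer classes given by a $B$-field. Taking $(Y,B')=(X,B)$, it identifies the image of the group of autoequivalences in $O(V_X)/\{\pm1\}$. It says nothing about the kernel of this representation. O'Grady's two deformation types are not treated here, since the initial bundles of Section \ref{bundles} come from symmetric powers of surfaces.

The description of partners as moduli spaces is proved only for untwisted fourfolds of $K3^{[2]}$-type. The same argument works whenever there is an admissible Hodge isometry $g$ for which the pair $\beta,g\beta$ is regular. By Remark \ref{why}, some admissible isometries are not even products of such isometries.

\begin{prob}
Let $(X,B)$ and $(Y,B')$ be derived equivalent twisted varieties of Kummer or $K3^{[n]}$-type. Is there always an equivalence whose kernel is a family of slope stable twisted bundles?
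\end{prob}

\begin{thebibliography}{MSYZ}
\small
\bibitem[AV]{AV} E.~Amerik, M.~Verbitsky, \emph{Rational curves on hyperk\"ahler manifolds}, IMRN (2015); \emph{Collections of orbits of hyperplane type in homogeneous spaces, homogeneous dynamics, and hyperk\"ahler geometry}, IMRN (2020).
\bibitem[Be]{Be} T.~Beckmann, \emph{Derived categories of hyper-K\"ahler manifolds: extended Mukai vector and integral structure}, Compos. Math. 159 (2023).
\bibitem[BLS]{BLS} D.~Bergh, V.~Lunts, O.~Schn\"urer, \emph{Geometricity for derived categories of algebraic stacks}, Selecta Math. 22 (2016).
\bibitem[Bl]{Bl} J.~Block, \emph{Duality and equivalence of module categories in noncommutative geometry}, CRM Proc. Lecture Notes 50 (2010).
\bibitem[BNS]{BNS} S.~Boissi\`ere, M.~Nieper-Wi{\ss}kirchen, A.~Sarti, \emph{Higher dimensional Enriques varieties and automorphisms of generalized Kummer varieties}, J. Math. Pures Appl. 95 (2011).
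\bibitem[BKR]{BKR} T.~Bridgeland, A.~King, M.~Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001).
\bibitem[BF]{BF} R.-O.~Buchweitz, H.~Flenner, \emph{A semiregularity map for modules and applications to deformations}, Compos. Math. 137 (2003).
\bibitem[CRV]{CRV} D.~Calaque, C.~Rossi, M.~Van den Bergh, \emph{C\u ald\u araru's conjecture and Tsygan's formality}, Ann. of Math. 176 (2012).
\bibitem[Ca1]{Ca1} A.~C\u ald\u araru, \emph{Derived categories of twisted sheaves on Calabi--Yau manifolds}, thesis, Cornell, 2000.
\bibitem[Ca2]{Ca2} A.~C\u ald\u araru, \emph{The Mukai pairing II: the Hochschild--Kostant--Rosenberg isomorphism}, Adv. Math. 194 (2005).
\bibitem[CS]{CS} A.~Canonaco, P.~Stellari, \emph{Twisted Fourier--Mukai functors}, Adv. Math. 212 (2007).
\bibitem[DWZ]{DWZ} W.~Donovan, C.~Wang, N.~Zhang, \emph{The D-equivalence conjecture for hyperk\"ahler varieties of generalized Kummer type}, arXiv:2611.04118.
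\bibitem[GHS]{GHS} V.~Gritsenko, K.~Hulek, G.~Sankaran, \emph{Abelianisation of orthogonal groups and the fundamental group of modular varieties}, J. Algebra 322 (2009).
\bibitem[Ha]{Ha} M.~Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. 14 (2001).
\bibitem[HT]{HT} B.~Hassett, Y.~Tschinkel, \emph{Hodge theory and Lagrangian planes on generalized Kummer fourfolds}, Mosc. Math. J. 13 (2013).
\bibitem[H1]{H1} D.~Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford, 2006.
\bibitem[H2]{H2} D.~Huybrechts, \emph{Derived and abelian equivalence of K3 surfaces}, J. Algebraic Geom. 17 (2008).
\bibitem[HMS]{HMS} D.~Huybrechts, E.~Macr\`i, P.~Stellari, \emph{Derived equivalences of K3 surfaces and orientation}, Duke Math. J. 149 (2009).
\bibitem[HS]{HS} D.~Huybrechts, P.~Stellari, \emph{Equivalences of twisted K3 surfaces}, Math. Ann. 332 (2005).
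\bibitem[KK]{KK} G.~Kapustka, M.~Kapustka, \emph{Constructions of derived equivalent hyper-K\"ahler fourfolds}, arXiv:2312.14543.
\bibitem[Kn]{Kn} M.~Kneser, \emph{Quadratische Formen}, Springer, 2002.
\bibitem[Mag]{Mag} P.~Magni, \emph{Derived equivalences of generalized Kummer varieties}, arXiv:2208.11183.
\bibitem[Mar1]{Mar1} E.~Markman, \emph{Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$-type are algebraic}, Compos. Math. 160 (2024).
\bibitem[Mar2]{Mar2} E.~Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, Springer Proc. Math. 8 (2011).
\bibitem[Mar3]{Mar3} E.~Markman, \emph{The monodromy of generalized Kummer varieties and algebraic cycles on their intermediate Jacobians}, J. Eur. Math. Soc. 25 (2023).
\bibitem[MM]{MM} D.~Mattei, R.~Meinsma, \emph{Obstruction classes for moduli spaces of sheaves and Lagrangian fibrations}, preprint, 2024.
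\bibitem[MSYZ]{MSYZ} D.~Maulik, J.~Shen, Q.~Yin, R.~Zhang, \emph{The D-equivalence conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles}, arXiv:2408.14775.
\bibitem[Mo]{Mo} G.~Mongardi, \emph{On the monodromy of irreducible symplectic manifolds}, Algebr. Geom. 3 (2016).
\bibitem[Mu1]{Mu1} S.~Mukai, \emph{Semi-homogeneous vector bundles on an abelian variety}, J. Math. Kyoto Univ. 18 (1978).
\bibitem[Mu2]{Mu2} S.~Mukai, \emph{On the moduli space of bundles on K3 surfaces I}, in: Vector bundles on algebraic varieties, Tata Institute, 1987.
\bibitem[OG]{OG} K.~O'Grady, \emph{Theta groups and projective models of hyperk\"ahler varieties}, preprint, 2022.
\bibitem[Og]{Og} K.~Oguiso, \emph{No cohomologically trivial nontrivial automorphism of generalized Kummer manifolds}, Nagoya Math. J. 239 (2020).
\bibitem[Or1]{Or1} D.~Orlov, \emph{Equivalences of derived categories and K3 surfaces}, J. Math. Sci. 84 (1997).
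\bibitem[Or2]{Or2} D.~Orlov, \emph{Derived categories of coherent sheaves on abelian varieties and equivalences between them}, Izv. Math. 66 (2002).
\bibitem[Per]{Per} A.~Perego, \emph{Kobayashi--Hitchin correspondence for twisted vector bundles}, Complex Manifolds 8 (2021).
\bibitem[Pe]{Pe} A.~Perry, \emph{The semiregularity theorem for equivariant noncommutative varieties}, arXiv:2604.00511.
\bibitem[Pl]{Pl} D.~Ploog, \emph{Equivariant autoequivalences for finite group actions}, Adv. Math. 216 (2007).
\bibitem[T]{T} L.~Taelman, \emph{Derived equivalences of hyperk\"ahler varieties}, Geom. Topol. 27 (2023).
\bibitem[V1]{V1} M.~Verbitsky, \emph{Hyperholomorphic bundles over a hyperk\"ahler manifold}, J. Algebraic Geom. 5 (1996).
\bibitem[V2]{V2} M.~Verbitsky, \emph{Tri-analytic subvarieties of hyperk\"ahler manifolds}, Geom. Funct. Anal. 5 (1995).
\bibitem[V3]{V3} M.~Verbitsky, \emph{Ergodic complex structures on hyperk\"ahler manifolds: an erratum}, arXiv:1708.05802.
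\bibitem[Ya]{Ya} Y.~Yang, \emph{Lifting derived equivalences of abelian surfaces to generalized Kummer varieties}, arXiv:2507.11358; \emph{Derived categories of generalized Kummer varieties: extended Mukai vector}, arXiv:2510.16279.
\bibitem[Yo]{Yo} K.~Yoshioka, \emph{Stability and the Fourier--Mukai transform II}, Compos. Math. 145 (2009).
\bibitem[Z]{Z} R.~Zhang, \emph{A twisted derived category of hyper-K\"ahler varieties of $K3^{[n]}$-type}, arXiv:2502.02143.
\end{thebibliography}
\end{document}
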